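\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\VV}{\mathbb V}
\newcommand{\calD}{\mathcal D}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\DeclareMathOperator{\dv}{div}

\title[The Bernstein problem in the Heisenberg groups]{Curvature-dimension inequalities along minimal hypersurfaces and the Bernstein problem in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C17 (49Q05, 35J93)}
\keywords{Bernstein problem; Heisenberg group; Intrinsic graphs; Curvature-dimension inequality}

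\begin{document}

\begin{abstract}
We show that every Heisenberg group $\HH^n$ with $n\ge2$ contains a smooth, entire, perimeter minimizing intrinsic graph which is not a vertical hyperplane. This answers the Bernstein problem for intrinsic graphs negatively in the remaining cases $n=2,3,4$. Our upper gradient bounds use a curvature-dimension inequality along minimal hypersurfaces, uniform over the Riemannian approximations of $\HH^n$. The same inequality shows that for $n\geq 2$, entire minimal intrinsic graphs of small slope are flat.
\end{abstract}

\maketitle

\section{Introduction}
Let $\varphi\colon\R^d\to\R$ solve the Euclidean minimal surface equation. Three facts about its graph are classical.
\begin{itemize}
\item[(a)] It minimizes area.
\item[(b)] It is a hyperplane if $d\le7$, and need not be one if $d\ge8$ \cite{BDG69}.
\item[(c)] It is a hyperplane, for any $d$, if $\nabla\varphi$ is bounded \cite{Mos61}.
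\end{itemize}

In the sub-Riemannian Heisenberg group $\HH^n$, the role of graphs is played by \emph{intrinsic graphs}, obtained by flowing from a vertical hyperplane along a left invariant horizontal vector field. Here (a) fails \cite{DGN08}, so minimality of the perimeter has to be assumed. The \emph{Bernstein problem} asks whether an entire, perimeter minimizing intrinsic graph of class $C^2$ must be a vertical hyperplane.

Barone Adesi, Serra Cassano and Vittone \cite{BSV07} proved that the answer is yes for $n=1$. They observed that it is no for $n\ge5$, by lifting the graphs of \cite{BDG69} from $\R^{2n}$, and left the cases $n=2,3,4$ open. The result for $n=1$ has since been extended to complete stable surfaces without characteristic points \cite{DGNP10,HRR10} and to lower regularity \cite{GaRi15,NiSe19}, although some regularity is needed \cite{MSV08}. For $n=2$, Giovannardi, Pinamonti and Verzellesi \cite{GPV24} obtained rigidity of stable hypersurfaces under additional structural conditions. To our knowledge, the problem itself has remained open for $n=2,3,4$. In these dimensions, (b) rules out counterexamples invariant under the center of the group.

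We prove that the answer is no for every $n\ge2$ (Theorem~\ref{th:main}). The Bernstein property therefore holds only in $\HH^1$. For (c), the situation is reversed: entire minimal intrinsic graphs of small slope are flat when $n\ge2$, but not when $n=1$ (Theorem~\ref{th:slope} and Remark~\ref{re:one}).

Our upper gradient bounds and Theorem~\ref{th:slope} use an analogue of the generalized curvature-dimension inequality
\begin{equation}\label{CD}
\Gamma_2^{h}(f)+\ell\,\Gamma_2^{v}(f)\ge\frac1d(Lf)^2+\Big(\rho_1-\frac1\ell\Big)\Gamma^{h}(f)+(\rho_{2,0}+\rho_{2,1}\ell)\Gamma^{v}(f),\qquad \ell>0,
\end{equation}
which Grong and Thalmaier \cite{GrTh16} established for sub-Laplacians $L$ of Riemannian foliations, extending Baudoin and Garofalo \cite{BaGa17}. See \cite{BaYa26} for later developments. The idea behind \eqref{CD} is to estimate the squared horizontal and vertical gradients $\Gamma^h$ and $\Gamma^v$ together. The skew-symmetric part of the horizontal Hessian contributes a positive multiple of $\Gamma^v$, and the vertical Bochner formula absorbs the mixed terms. We carry out this computation along a minimal hypersurface, for the defining function of the hypersurface.

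We look for a graph over the horizontal variables which is also an intrinsic graph. It then minimizes perimeter automatically. There are two difficulties.
\begin{enumerate}[(i)]
\item The equation is degenerate. It can be approximated using the co-metrics $\Gamma^h+\ell\Gamma^v$, as in \cite{Pau04,CHY07}, but their Ricci curvature is unbounded from below as $\ell\to0$.
\item Being an intrinsic graph requires a positive \emph{lower} bound for a horizontal derivative, which must survive in the limit.
\end{enumerate}

Section~\ref{sec:def} contains the definitions. In Section~\ref{sec:CD}, we prove the curvature-dimension inequality and use it to deal with (i). In Section~\ref{sec:ex}, we deal with (ii) through a maximum principle for a combination of a horizontal and a vertical derivative, and construct the example. Apart from classical results, the construction relies only on a regularity theorem of Capogna, Citti and Manfredini, stated as Theorem~\ref{th:CCM}.

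\subsection{Notations and conventions}
For $y\in\R^n$ we write $y=(y_1,y')$. The symbols $\nabla$, $\Delta$ and $\dv$ without subscript are Euclidean and act in $y$. We let $\BB_R\subset\R^n$ be the open ball of radius $R$ about $0$, and $\BB_R^+=\BB_R\cap\{y_1>0\}$. Smooth means $C^\infty$. Unless otherwise stated, $n\ge2$.

\section{Minimal hypersurfaces in the Heisenberg group}\label{sec:def}

\subsection{The group and its Riemannian approximations}
We realize $\HH^n$ as $\R^n\times\R^n\times\R$ with product
$(x,y,t)(\tilde x,\tilde y,\tilde t)=(x+\tilde x,y+\tilde y,t+\tilde t+y\cdot\tilde x)$.
A left invariant frame is
$$X_j=\partial_{x_j}+y_j\partial_t,\qquad Y_j=\partial_{y_j},\qquad T=\partial_t.$$
The \emph{perimeter} $P(E;O)$ of a measurable set $E$ in an open set $O$ is the supremum of $\int_E\sum_j(X_j\phi_j+Y_j\psi_j)$ over $(\phi,\psi)\in C_c^1(O;\R^{2n})$ with $|(\phi,\psi)|\le1$. We say that $\partial E$ is \emph{perimeter minimizing} if $P(E;O)\le P(E';O)$ whenever $O$ is bounded and $E\triangle E'\Subset O$.

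For $\ell\ge0$, let $Z_0=\sqrt\ell\,T$ and let $Z_1,\dots,Z_{2n}$ be the fields $X_j,Y_j$. Put
$$\nabla_\ell f=(Z_0f,\dots,Z_{2n}f)\in\R^{2n+1},\qquad \Delta_\ell=\textstyle\sum_iZ_i^2,$$
so that $|\nabla_\ell f|^2=\Gamma^h(f)+\ell\Gamma^v(f)$ with $\Gamma^v(f)=(Tf)^2$. Define a skew-symmetric map $J$ of $\R^{2n+1}$ by
$$[Z_i,Z_j]=J_{ij}T,\qquad J_{ij}=\langle Je_i,e_j\rangle.$$
Then $Je_0=0$ and $J^2=-I$ on $e_0^\perp$.

\subsection{Second order operators along a hypersurface}
Let $\Sigma$ be a smooth hypersurface with defining function $F$, and assume that $\nabla_\ell F\ne0$ on $\Sigma$. For $\ell=0$, this says that $\Sigma$ has no \emph{characteristic points}. Define
$$\nu=\frac{\nabla_\ell F}{|\nabla_\ell F|},\qquad\alpha=\frac{TF}{|\nabla_\ell F|},\qquad \Pi=I-\nu\otimes\nu,$$
$$Df=\Pi\nabla_\ell f,\qquad \calD f=\textstyle\sum_{i,j}\Pi_{ij}Z_iZ_jf,\qquad \calL f=\calD f-\alpha\langle J\nu,Df\rangle.$$
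We call $\Sigma$ \emph{$\ell$-minimal} if the mean curvature $\sum_iZ_i\nu_i=\calD F/|\nabla_\ell F|$ vanishes on $\Sigma$. Since $DF=0$, we have $\calD(gF)=g\calD F$ on $\Sigma$ for any smooth $g$. Hence the definition does not depend on $F$, and on an $\ell$-minimal $\Sigma$ the values of $Df$, $\calD f$ and $\calL f$ depend only on $f|_\Sigma$. At a local maximum of $f|_\Sigma$, we have $Df=0$ and $\calL f=\calD f\le0$.

\subsection{Two kinds of graphs}
Let $\VV=\{y_1=0\}$, with coordinates $(x,y',t)$. The \emph{intrinsic graph} of a function $\varphi$ on an open subset of $\VV$ is
$$\{w\cdot\exp(\varphi(w)Y_1)\}=\{y_1=\varphi(x,y',t)\}.$$
It is \emph{entire} if $\varphi$ is defined on all of $\VV$. A \emph{vertical hyperplane} is the zero set of a non-constant affine function of $(x,y)$. Let $Z_i^\varphi$ run over the fields $Z_0$, $\partial_{x_1}+\varphi T$, and $X_j,Y_j$ with $j\ge2$, and put $\nabla_\ell^\varphi\varphi=(Z_i^\varphi\varphi)_i$. The graph is $\ell$-minimal if and only if
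\begin{equation}\label{intr}
\sum_iZ_i^\varphi\left(\frac{Z_i^\varphi\varphi}{\sqrt{1+|\nabla^\varphi_\ell\varphi|^2}}\right)=0.
\end{equation}
Lipschitz vanishing viscosity solutions of this equation are smooth, in the following sense.

\begin{theorem}[\cite{CCM10}]\label{th:CCM}
Let $n\ge2$, let $\Omega\subset\VV$ be open and let $\ell_k\downarrow0$. Assume that $\varphi_k\in C^\infty(\Omega)$ solve \eqref{intr} with $\ell=\ell_k$, are bounded in the Euclidean Lipschitz norm on compact sets, and converge locally uniformly to $\varphi$. Then $\varphi\in C^\infty(\Omega)$.
\end{theorem}

We also consider hypersurfaces $\{t=u(y)\}$, with $u$ independent of $x$. Taking $F=t-u$ gives
$$W:=|\nabla_\ell F|=\sqrt{|\nabla u|^2+|y|^2+\ell},\qquad\alpha=1/W.$$
The graph is $\ell$-minimal if and only if
\begin{equation}\label{M}
\calM_\ell u:=W^3\dv(\nabla u/W)=W^2\Delta u-\nabla^2u(\nabla u,\nabla u)-y\cdot\nabla u=0.
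\end{equation}
For $\ell=0$, this is the Euler--Lagrange equation of a Grushin perimeter, compare \cite{FrMo16}. The following calibration argument is standard, see \cite{BSV07,CHY07}.

\begin{lemma}\label{lem:cal}
If $u\in C^\infty(\R^n)$ satisfies $\calM_0u=0$ and $\nabla u(0)\neq0$, then $\{t=u(y)\}$ is perimeter minimizing.
\end{lemma}
\begin{proof}
The horizontal unit field $\nu=W^{-1}\sum_j(y_jX_j-\partial_ju\,Y_j)$ is smooth and divergence free on all of $\HH^n$. Let $E=\{t<u\}$ and $E\triangle E'\Subset O$. If $\chi\in C_c^\infty(O;[0,1])$ equals $1$ near the closure of $E\triangle E'$, then $\chi\nu$ is divergence free there. Hence its divergence has the same integral over $E'$ as over $E$, and $P(E';O)\ge\int\chi\,dP(E;\cdot)$. Now let $\chi\uparrow1$.
\end{proof}

\section{The curvature-dimension inequality along a minimal hypersurface}\label{sec:CD}

\subsection{Horizontal and vertical Bochner formulas}
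Write $S=\sum_k|D\nu_k|^2$.

\begin{proposition}\label{prop:CD}
Let $\ell\ge0$. On any $\ell$-minimal hypersurface,
\begin{enumerate}[\rm(a)]
\item $S\ge\frac{n-1}2\alpha^2$,
\item $\calL\alpha=-\big(S+\alpha^2|J\nu|^2-2\langle J\nu,D\alpha\rangle\big)\alpha$,
\item $\calL\nu=-S\nu+\Pi\big(2JD\alpha-\alpha^2J^2\nu\big)$.
\end{enumerate}
\end{proposition}

Formula (b) is the familiar Jacobi equation of the Killing field $T$. What matters for us is that no negative power of $\ell$ appears. The relation to \eqref{CD} is as follows. Let $\ell=0$, fix a unit vector $e\perp e_0$, and put $\omega=1-\langle\nu,e\rangle$. Then $J^2\nu=-\nu$ and $|\Pi e|^2\le2\omega$, so (c) gives
\begin{equation}\label{omega}
\calL\omega\ge(1-\omega)S-2\sqrt{2\omega}\,|D\alpha|.
\end{equation}
Adding (b) and using Young's inequality, we get for every $\lambda>0$
$$\calL\omega+\frac\lambda2\calL\alpha^2\ge(1-\omega-\lambda\alpha^2)S-3\lambda\alpha^4-\frac4\lambda\,\omega.$$
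Here $\omega$ plays the part of $\Gamma^h$ and $\alpha^2$ that of $\Gamma^v$. By (a), the counterpart of $\rho_{2,0}$ is $(n-1)/2$, which is positive exactly when $n\ge2$.

\subsection{Proof of Proposition~\ref{prop:CD}}
By the method of characteristics, we can locally choose $F$ with $|\nabla_\ell F|=1$. Then $\nu=\nabla_\ell F$ and $\alpha=TF$. The matrix $h_{ij}=Z_i\nu_j$ satisfies $h_{ij}-h_{ji}=\alpha J_{ij}$. Write $\partial_v=\sum_iv_iZ_i$. Differentiating $|\nu|^2=1$ gives
$$\textstyle\sum_jh_{ij}\nu_j=0,\qquad \partial_\nu\nu=\alpha J\nu,\qquad\partial_\nu\alpha=0.$$
Hence $D\alpha=\nabla_\ell\alpha$, $\calL=\Delta_\ell-\partial_\nu^2$ and $S=|\Pi h\Pi|^2$, in the Hilbert--Schmidt norm. The skew-symmetric part of $\Pi h\Pi$ has squared norm
$$\tfrac14\alpha^2|\Pi J\Pi|^2=\tfrac14\alpha^2\big(2n-2|J\nu|^2\big),$$
which proves (a).

The function $\Delta_\ell F$ vanishes on $\Sigma$, so $d(\Delta_\ell F)=\kappa\,dF$ along $\Sigma$ for some function $\kappa$. We have $[T,\Delta_\ell]=0$ and $[Z_k,\Delta_\ell]=2\sum_iJ_{ki}Z_iT$. Therefore, on $\Sigma$,
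$$\calL\alpha=\kappa\alpha,\qquad \calL\nu=\kappa\nu+2JD\alpha-\alpha^2J^2\nu.$$
From $\calL|\nu|^2=0$ we get $\langle\nu,\calL\nu\rangle=-S$. Thus $\kappa=-S-\alpha^2|J\nu|^2+2\langle J\nu,D\alpha\rangle$, and (b) and (c) follow.\qed

\subsection{Gradient bounds independent of $\ell$}

\begin{lemma}\label{lem:grad}
Let $\ell>0$ and let $u$ be a smooth solution of $\calM_\ell u=0$.
\begin{enumerate}[\rm(a)]
\item $W$ has no interior local maximum.
\item Let $\ell\le1$, $\varrho\ge2$ and $M\geq1$. If $u$ is defined on $\overline\BB_{\varrho+1}$ and $|u|\le M$ there, then $W\le C(n,\varrho,M)$ on $\BB_\varrho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\alpha=1/W>0$, Proposition~\ref{prop:CD}~(a) and (b) give
\begin{equation}\label{super}
\calD\alpha\le-\tfrac{n-1}2\alpha^3+3\alpha|D\alpha|.
\end{equation}
So $\alpha$ has no local minimum, which is (a).

For (b), it is then enough to bound $W(y_0)$ when $|y_0|=\varrho$. We use the cut-off of Korevaar \cite{Kor86}. On functions of $y$, we have $\calD f=a^{ij}\partial_{ij}f$ and $|Df|^2=a^{ij}\partial_if\partial_jf$, where $(a^{ij})=I-\nabla u\otimes\nabla u/W^2$. On the unit ball about $y_0$, we have $W\ge|y|\ge1$ and $(a^{ij})\ge W^{-2}I$. Put
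$$\phi=1-|y-y_0|^2+\frac{u-M}{4M},\qquad\eta=e^{K\phi}-1.$$
Then $\phi\le1$, $\phi(y_0)\ge\frac12$, and $\phi\le0$ on the boundary of this ball. Since $\calD u=y\cdot\nabla u/W^2$, we also have $\calD\phi\ge-2n-1$.

The function $\eta W$ has a positive maximum $c$ at an interior point. There, $\eta-c\alpha$ attains its maximum, so \eqref{super} gives $\calD\eta\le c\calD\alpha\le3|D\eta|$. It follows that
$$K|D\phi|^2\le3|D\phi|+2n+1.$$
For $K=K(n,M)$ large, this forces $|D\phi|\le1/(8M)$. On the other hand,
$$|D\phi|\ge\frac1W\Big(\frac{|\nabla u|}{4M}-2\Big).$$
Hence $W\le C(\varrho,M)$ at this point, and $(e^{K/2}-1)W(y_0)\le c\le e^KC(\varrho,M)$.
\end{proof}

\subsection{Graphs of small slope}
The next result is not needed in Section~\ref{sec:ex}. The test function in its proof is in the spirit of \cite{EcHu90}, with $\alpha$ in place of the second fundamental form.

\begin{theorem}\label{th:slope}
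Let $n\ge2$ and let $\varphi\in C^\infty(\VV)$ solve \eqref{intr} with $\ell=0$. If $|\nabla_0^\varphi\varphi|\le1/15$, then its graph is a vertical hyperplane.
\end{theorem}
\begin{proof}
Let $e$ be the direction of $Y_1$. Then $\sqrt{2\omega}\le1/15$, and hence $|D\omega|\le\sqrt S\,|\Pi e|\le\sqrt S/15$. Put $\eta(x,y,t)=\eta_1(x/R,y/R,t/R^2)$, where $\eta_1\in C_c^\infty(\HH^n;[0,1])$ equals $1$ near $0$. If $\alpha\eta\not\equiv0$ on the graph, then
$$\Phi=\log|\alpha|+15\omega+\log\eta$$
attains a maximum on it. At that point, $b:=|D\log|\alpha||\le\sqrt S+|D\log\eta|$. By Proposition~\ref{prop:CD}~(b) and \eqref{omega},
$$\calL\log|\alpha|\ge-S-\alpha^2-2|\alpha|b-b^2,\qquad15\calL\omega\ge14S-2|\alpha|b.$$
Using $4|\alpha|b\le2\alpha^2+2b^2$ and $\alpha^2\le2S$, we obtain
\begin{align*}
0\ge\calL\Phi&\ge13S-3\alpha^2-3b^2+\calL\log\eta\\
&\ge S-6|D\log\eta|^2+\calL\log\eta\ge\frac{\alpha^2}2-\frac C{(R\eta)^2}-\frac{C|\alpha|}{R\eta}.
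\end{align*}
So $|\alpha|\eta\le C/R$ at the maximum and, since $\omega$ is bounded, everywhere. Letting $R\to\infty$ gives $\alpha=0$, that is, $T\varphi=0$. Now \eqref{intr} is the Euclidean minimal surface equation and $\varphi$ has bounded gradient, so $\varphi$ is affine by \cite{Mos61}.
\end{proof}

\begin{remark}\label{re:one}
Theorem~\ref{th:slope} fails for $n=1$, by examples of the type found in \cite{BSV07,DGN08}. For a smooth increasing function $c$ with $|c|$ as small as we like, define $\varphi(x,\tau+c(\tau)x^2/2)=c(\tau)x$. This is an entire solution whose intrinsic gradient is $c(\tau)$.
\end{remark}

\section{An entire minimizing graph which is not vertical}\label{sec:ex}

\subsection{The counterexample}
Let $\gamma$ be the positive root of $\gamma^2+(n-1)\gamma=1$. For $n\ge2$, we have $\gamma\le(\sqrt5-1)/2<2/3$.

\begin{theorem}\label{th:main}
For every $n\ge2$, there exist $u\in C^\infty(\R^n)$ and constants $a,C>0$ such that
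$$\calM_0u=0,\qquad\partial_1u\ge a,\qquad\big|u(y)-y_1|y|^\gamma\big|\le C|y_1|$$
on $\R^n$. The hypersurface $\Sigma=\{t=u(y)\}\subset\HH^n$ is the entire intrinsic graph of a smooth function. It is perimeter minimizing and is not a vertical hyperplane.
\end{theorem}

The proof is given in Section~\ref{sec:proof}. Together with the case $n=1$ in \cite{BSV07}, the theorem settles the Bernstein problem in all dimensions. A perimeter minimizing hypersurface is stable, so it also shows that the classification in \cite{DGNP10,HRR10} has no direct analogue for $n\ge2$.

\begin{corollary}
Every entire, perimeter minimizing intrinsic graph of class $C^2$ in $\HH^n$ is a vertical hyperplane if and only if $n=1$. For each $n\ge2$, there is a smooth, complete, embedded, stable minimal hypersurface in $\HH^n$ which has no characteristic points and is nowhere tangent to $T$.
\end{corollary}

\subsection{A convenient choice of variables}
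Let $u$ be smooth, odd in $y_1$ and invariant under the action of $O(n-1)$ on $y'$. By Whitney's theorem on even functions \cite{Whi43},
$$u=y_1U(\xi,\zeta),\qquad\xi=y_1^2/2,\quad\zeta=s^2/2,\quad s=|y'|,$$
with $U$ smooth. Put $A=U_\xi$, $B=U_\zeta$ and $m^2=2\xi+2\zeta+\ell$. Further, let
$$f=\partial_1u=U+2\xi A,\qquad g=\partial_su=y_1sB,\qquad\text{so that } g^2=4\xi\zeta B^2.$$
In the variables $(y_1,s)$,
$$\calM_\ell u=(m^2+g^2)u_{11}+(m^2+f^2)u_{ss}-2fgu_{1s}+(n-2)W^2g/s-y_1f-sg.$$
We have $u_{11}=y_1f_\xi$, $u_{1s}=sf_\zeta$ and $u_{ss}=y_1(B+2\zeta B_\zeta)$, where
$$f_\xi=3A+2\xi A_\xi,\qquad f_\zeta=B+2\xi B_\xi.$$
Therefore
\begin{align}\label{MU}
\frac{\calM_\ell u}{y_1}={}&(m^2+g^2)f_\xi+(m^2+f^2)\big((n-1)B+2\zeta B_\zeta\big)\\
&-4\zeta fBf_\zeta+(n-2)g^2B-f-2\zeta B.\nonumber
\end{align}

\subsection{Barriers}
We use the following comparison principle. If $\calM_\ell w>0=\calM_\ell u$ in a bounded domain and $w\le u$ on its boundary, then $w\le u$ inside. Indeed, at an interior maximum of $w-u$ we would have $\calM_\ell w\le\calM_\ell u$. The same holds with all inequalities reversed.

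The first pair of barriers fixes the behavior at infinity. Let $G(y)=(1+|y|^2)^{\gamma/2}$.

\begin{lemma}\label{lem:outer}
There are $K,\delta>0$ such that $w_\pm=\delta y_1(G\pm K)$ satisfy $\calM_\ell w_+<0<\calM_\ell w_-$ on $\{y_1>0\}$ for all $\ell\in[0,1]$.
\end{lemma}
\begin{proof}
Write $\calM_\ell w=\Lambda_\ell w+N(w)$, where
$$\Lambda_\ell w=(|y|^2+\ell)\Delta w-y\cdot\nabla w,\qquad N(w)=|\nabla w|^2\Delta w-\nabla^2w(\nabla w,\nabla w).$$
We have $\Lambda_\ell y_1=-y_1$, and $\Lambda_0(y_1|y|^\gamma)=0$ by the choice of $\gamma$. At infinity, $G-|y|^\gamma=O(|y|^{\gamma-2})$, with the corresponding bounds on derivatives. So for some $K>1$ and all $\ell\in[0,1]$, we have $|\Lambda_\ell(y_1G)|\le(K-1)|y_1|$. Hence $\mp\Lambda_\ell w_\pm\ge\delta y_1$ for $y_1>0$.

The function $N(w_\pm)$ is odd in $y_1$, and
$$|\partial_1N(w_\pm)|\le C\delta^3(1+|y|)^{3\gamma-2}\le C\delta^3$$
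with $C$ independent of $\delta$. Thus $|N(w_\pm)|\le C\delta^3|y_1|$, and it suffices to take $\delta$ small.
\end{proof}

The next barrier prevents a characteristic point from forming at the origin.

\begin{lemma}\label{lem:inner}
There is $\mu\in(0,1)$ such that for all $a>0$ and $\ell\ge0$, the function
$$w_a=a\,y_1\Big(1+\frac{6y_1^2+2|y'|^2}{a^2}\Big)^{\mu/2}$$
satisfies $\calM_\ell w_a>0$ on $\{y_1>0\}$.
\end{lemma}
Note that $w_a/y_1\ge a$, while $w_a/y_1\to0$ uniformly on bounded sets as $a\to0$.
\begin{proof}
Since $w_a(y)=a^2w_1(y/a)$ and $\calM_\ell w_a(y)=a^2(\calM_{\ell/a^2}w_1)(y/a)$, we may take $a=1$. Then $U=Q^{\mu/2}$ with $Q=1+6y_1^2+2s^2$. Put
$$p=6y_1^2/Q,\qquad q=2s^2/Q,\qquad k=2-\mu,\qquad\theta=U^2/Q=(1-p-q)^{1-\mu}.$$
We compute
\begin{gather*}
A=3B=6\mu U/Q,\qquad f=(1+\mu p)U,\qquad g^2=\mu^2pqU^2/3,\\
f_\xi=(3-kp)A,\qquad f_\zeta=(1-kp)B,\qquad B+2\zeta B_\zeta=(1-kq)B.
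\end{gather*}
In \eqref{MU}, the terms containing $\ell$ or $n-2$ add up to
$$\ell B(10-3kp-kq)+(n-2)(|\nabla u|^2+|y|^2+\ell)B\ge0.$$
Dropping them gives $\calM_\ell w_1/w_1\ge P(\mu,p,q,\theta)$, where $P$ is the polynomial
\begin{align*}
P={}&\mu(p/3+q)(10-3kp-kq)-1-\mu p-\mu q\\
&+2\mu\theta\big[\mu^2pq(3-kp)+(1+\mu p)^2(1-kq)-2\mu q(1+\mu p)(1-kp)\big].
\end{align*}
For $p,q\ge0$ and $p+q\le1$, we have
\begin{align*}
P(1,p,q,1)&=1+\tfrac{19}3p+p^2+q\big(3-\tfrac43p-q\big)>0,\\
P(1,p,q,0)&=\tfrac13p^2+6q+q^2>0\qquad\text{if }p+q=1.
\end{align*}
As $P$ is affine in $\theta\in[0,1]$, it follows that $P(1,p,q,\theta)>0$ whenever $\theta=1$ or $p+q=1$.

Suppose that the lemma fails for a sequence $\mu_i\uparrow1$. Then $P(\mu_i,p_i,q_i,\theta_i)\le0$ at some points with $\theta_i=(1-p_i-q_i)^{1-\mu_i}$. Any limit point of $(p_i,q_i,\theta_i)$ has $\theta=1$ or $p+q=1$, a contradiction.
\end{proof}

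\subsection{Monotonicity for the Dirichlet problem}
For $F=t-u$, we have $y_1Y_1F+tTF=-y_1^3A$ on the graph. The inequality $A>0$ below thus pairs the horizontal derivative that we need to control with the vertical one.

\begin{proposition}\label{prop:mono}
For any $R,\beta,\ell>0$, there is a unique $u\in C^\infty(\overline\BB_R)$ with $\calM_\ell u=0$ and $u=\beta y_1$ on $\partial\BB_R$. It has the form $u=y_1U(\xi,\zeta)$, where $U$, $A$ and $B$ are positive on the triangle $\{\xi,\zeta\ge0,\ \xi+\zeta\le R^2/2\}$. In particular, $\partial_1u\ge U(0,0)$ on $\BB_R$.
\end{proposition}

\begin{proof}
\emph{Existence.} With $\sigma=1/\ell$, the equation reads $\Delta u+\sigma\calM_0u=0$. For $\sigma=0$, the solution is $\beta y_1$. The linearized operator has no term of order zero, so the set of $\sigma\ge0$ admitting a solution is open.

For $w=\beta y_1\pm(|y|^2-R^2)$, we have
$$\pm\calM_\ell w\ge2(n-1)|\nabla w|^2+2nm^2-|y||\nabla w|>0.$$
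Hence $|u-\beta y_1|\le R^2-|y|^2$, and $|\nabla u|\le\beta+2R$ on $\partial\BB_R$. By Lemma~\ref{lem:grad}~(a),
$$|\nabla u|^2+|y|^2\le(\beta+2R)^2+R^2\quad\text{on }\BB_R.$$
The global H\"older gradient estimate and Schauder theory \cite[Chapters 6 and 13]{GiTr01} now show that the set of admissible $\sigma$ is closed. So a solution exists for every $\sigma\geq0$. It is unique by \cite[Theorem 10.1]{GiTr01}, and is a $C^1$ function of $\sigma$ with values in $C^3(\overline\BB_R)$. By uniqueness, it is odd in $y_1$ and $O(n-1)$-invariant. Comparison on $\BB_R^+$ with $w_a$, for $a$ small, gives $U>0$.

\emph{Positivity on the hypotenuse.} We have $\calM_\ell(\beta y_1)=-\beta y_1$. So for small $\varepsilon>0$, the function $y_1(\beta-\varepsilon(R^2-|y|^2))$ is a strict supersolution on $\BB_R^+$. Therefore
$$U\le\beta-\varepsilon(R^2-2\xi-2\zeta),$$
with equality on the hypotenuse. It follows that $A=B\ge2\varepsilon$ there.

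\emph{Positivity for small $\sigma$.} The functions $A=(y_1\partial_1u-u)/y_1^3$ and $B=\partial_su/(y_1s)$ are averages of third derivatives of $u$, up to constant factors. Hence they depend continuously on $u\in C^3(\overline\BB_R)$ in the uniform norm. Differentiating the equation at $\sigma=0$ gives
$$u=\beta y_1+\frac{\sigma\beta}{2(n+2)}\,y_1(|y|^2-R^2)+o(\sigma)\quad\text{in }C^3.$$
So $A$ and $B$ both equal $\sigma\beta/(n+2)+o(\sigma)$, and are positive for small $\sigma>0$.

\emph{Positivity for all $\sigma$.} Suppose that there is a first $\sigma>0$ at which positivity fails. For this $\sigma$ we have $A,B\ge0$ and $f\ge U>0$, and one function $\psi\in\{A,B\}$ vanishes at a point off the hypotenuse. Introduce
$$\calK=2\xi(m^2+g^2)\partial_\xi^2+2\zeta(m^2+f^2)\partial_\zeta^2-8\xi\zeta fB\,\partial_\xi\partial_\zeta.$$
Its coefficient matrix is positive semi-definite, since $4\xi\zeta f^2g^2=(4\xi\zeta fB)^2$. Whether the zero lies in the interior, on an edge or at the origin, we have at that point
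\begin{equation}\label{min}
\psi_\xi\ge0,\quad\psi_\zeta\ge0,\quad\xi\psi_\xi=\zeta\psi_\zeta=0,\quad\calK\psi\ge0.
\end{equation}
Below, all terms are evaluated at this point. Recall that $A_\zeta=B_\xi$.

Assume first that $\psi=A$. Then $f_\xi=0$ and $\zeta B_\xi=0$. Put $E=(n-1)B+2\zeta B_\zeta$. Differentiating \eqref{MU} in $\xi$ gives
$$0=\calK A+5(m^2+g^2)A_\xi+(n-1)(m^2+f^2)A_\zeta+2E+4(n-2)\zeta B^3.$$
By \eqref{min}, $E+2(n-2)\zeta B^3\le0$. But \eqref{MU} itself gives
$$(m^2+f^2)\big(E+2(n-2)\zeta B^3\big)=f+2\zeta B+4\zeta fB^2+2(n-2)\zeta B^3(m^2+f^2-2\xi),$$
and the right side is positive because $m^2>2\xi$. This is a contradiction.

Assume next that $\psi=B$. Then $g=0$, $f_\zeta=0$ and $\zeta B_\zeta=0$. Differentiating \eqref{MU} in $\zeta$ gives
$$0=\calK B+3m^2B_\xi+(n+1)(m^2+f^2)B_\zeta+2f_\xi,$$
so $f_\xi\le0$ by \eqref{min}. But \eqref{MU} gives $m^2f_\xi=f>0$, again a contradiction.

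Finally, $\partial_1u=U+2\xi A\ge U\ge U(0,0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:proof}
Take $K$ and $\delta$ from Lemma~\ref{lem:outer}. For each integer $j\geq1$, let $u_j=y_1U_j$ be the solution in Proposition~\ref{prop:mono} with $R=j$, $\ell=1/j$ and $\beta=\delta(1+j^2)^{\gamma/2}$. Comparison with $w_\pm$ on $\BB_j^+$ gives
\begin{equation}\label{sandwich}
|u_j-\delta y_1G|\le\delta K|y_1|\quad\text{on }\BB_j.
\end{equation}
Fix $R_0$ such that $G\ge K+1$ on $\partial\BB_{R_0}$. Then fix $a>0$ such that $w_a\le\delta y_1$ on $\BB_{R_0}^+$. For $j\ge R_0$, \eqref{sandwich} gives $u_j\ge w_a$ on $\partial\BB_{R_0}^+$, and hence on $\BB_{R_0}^+$ by Lemma~\ref{lem:inner}. Thus $U_j(0,0)\ge a$, and Proposition~\ref{prop:mono} yields
\begin{equation}\label{lower}
\partial_1u_j\ge a\quad\text{on }\BB_j.
\end{equation}

By \eqref{sandwich} and Lemma~\ref{lem:grad}~(b), the gradients $\nabla u_j$ are bounded on each compact set, uniformly in $j$. Passing to a subsequence, $u_j$ converges locally uniformly to a locally Lipschitz function $u$. On compact subsets of $\R^n\setminus\{0\}$, the equations \eqref{M} are uniformly elliptic along the $u_j$. The interior estimates of \cite[Chapters 6 and 13]{GiTr01} then show that $u$ is smooth and solves $\calM_0u=0$ away from the origin.

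It remains to treat the origin. Let
$$\Omega=\{(x,y',t)\in\VV:|y'|<1/2,\ |t|<a/2\}.$$
By \eqref{lower} and oddness in $y_1$, the equation $t=u_j(y_1,y')$ defines a smooth function $y_1=\varphi_j$ on $\Omega$ with $|\varphi_j|<1/2$. It is independent of $x$. Its intrinsic graph is part of $\{t=u_j\}$, so $\varphi_j$ solves \eqref{intr} with $\ell=1/j$. Moreover,
$$|\partial_t\varphi_j|\le a^{-1},\qquad|\nabla_{y'}\varphi_j|\le a^{-1}\sup_{\BB_1}|\nabla u_j|\le C.$$
The $\varphi_j$ converge uniformly to the function $\varphi$ determined by $t=u(\varphi,y')$. By Theorem~\ref{th:CCM}, $\varphi$ is smooth. Since $u$ is Lipschitz near $0$, we have $\partial_t\varphi>0$. The inverse function theorem then shows that $u$ is smooth near $0$.

By continuity, $\calM_0u=0$ and $\partial_1u\ge a$ on all of $\R^n$. The bound \eqref{sandwich} passes to the limit, and $|G-|y|^\gamma|\le1$. Replacing $u$ by $\lambda^2u(y/\lambda)$ with $\delta\lambda^{1-\gamma}=1$ gives the stated asymptotics, with a new constant $a>0$.

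Since $\partial_1u\ge a$, the map $y_1\mapsto u(y_1,y')$ is a diffeomorphism of $\R$ for every $y'$. Hence $\Sigma$ is the intrinsic graph of a smooth function on all of $\VV$. It is perimeter minimizing by Lemma~\ref{lem:cal}. Finally, $T$ is everywhere transverse to $\Sigma$, so $\Sigma$ is not a vertical hyperplane.\qed

\begin{remark}
As $\lambda\to0$, the dilates $\{t=\lambda^2u(y/\lambda)\}$ converge to the cone $\{t=0\}$, which is characteristic along $\{y=0\}$. At the origin, they have $\alpha=1/(\lambda\,\partial_1u(0))$, so $S\to\infty$ by Proposition~\ref{prop:CD}~(a). Hence for no $n\ge2$ do smooth perimeter minimizing intrinsic graphs satisfy a universal interior bound on $S$.
\end{remark}

\end{document}
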